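\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\G{\Gamma}
\def\e{\varepsilon}
\def\s{\sigma}
\def\wt{\widetilde}
\def\D{\mathrm{Diff}^1_+[0,1)}
\def\Germ{\mathcal{G}}
\def\LO{\mathrm{LO}}

\newenvironment{pfof}[1]{\par\medskip\noindent{\em Proof of #1.}}{\hfill$\square$\par\medskip}

\begin{document}

\begin{abstract}
We strengthen Thurston's stability theorem in dimension one: every countable group of
$C^1$ diffeomorphisms of the interval, or of one-sided $C^1$ germs, preserves a probability
measure on its space of left orders. In particular it has a recurrent order in the sense of
Witte Morris. We deduce a stability theorem for normal subgroups, and show that the braid
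group $B_4$ has no faithful $C^1$ action on the interval.
\end{abstract}

\title[recurrent orders and $C^1$ diffeomorphisms]{Recurrent orders and groups of $C^1$ diffeomorphisms of the interval}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\D$ be the group of orientation-preserving $C^1$ diffeomorphisms of $[0,1)$, and let
$\Germ$ be the group of their germs at $0$. Thurston's stability theorem \cite{Th} implies
that both groups are {\em locally indicable}: every non-trivial finitely generated subgroup
maps onto $\Z$. This is the basic algebraic restriction on $C^1$ actions in dimension one.

A stronger property was introduced by Witte Morris \cite{Mo}. We identify a left order on a
group $G$ with its positive cone, that is, a subsemigroup $P$ such that
$G=P\sqcup P^{-1}\sqcup\{1\}$. The order is {\em recurrent} if, for each $h\in G$ and each
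finite set $F\subset G$, we have
$$h^nPh^{-n}\cap F=P\cap F$$
for infinitely many $n>0$. Witte Morris showed that countable amenable left-orderable groups
have recurrent orders, and that groups with recurrent orders are locally indicable. He also
observed that $F_2\ltimes\Z^2$, where $F_2$ is free of finite index in $\mathrm{SL}_2(\Z)$, is
locally indicable but has no recurrent order.

Navas \cite{Na} then proved that this same group does not embed in $\D$, so that the converse
of Thurston's theorem is false. His argument is specific to groups of this shape, and leaves
open the general question that the example raises: {\em does every countable group of $C^1$
diffeomorphisms of the interval have a recurrent order?} Other obstructions to $C^1$
regularity have been found, see for example \cite{Ca,BMNR,BKKT,RT,KKR}. They concern
particular actions or particular configurations of subgroups. As far as we know, no
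orderability property stronger than local indicability has been established for all such groups.

We answer the question in the affirmative by proving something stronger. The positive cones of
a countable group $G$ form a compact subset $\LO(G)$ of $\{0,1\}^G$, on which $G$ acts by
conjugation. By an {\em invariant random left order} on $G$ we mean a $G$-invariant Borel
probability measure on $\LO(G)$. The point masses among these measures are the bi-invariant
orders.

\begin{thmA}\label{main}
Every countable subgroup of $\D$ or of $\Germ$ has an invariant random left order.
\end{thmA}

No amenability is assumed here. Witte Morris's application of Poincar\'e recurrence now gives
the answer to the question.

\begin{thmA}\label{recurrent}
Every countable subgroup of $\D$ or of $\Germ$ has a recurrent left order.
\end{thmA}

Both theorems apply also to the closed interval, by restriction. We do not use Thurston's
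theorem, so we obtain in passing another proof of its one-dimensional case.

The idea is to let a random sequence of points decide the order: an element is positive if it
pushes to the right the first point of the sequence that it moves. Applying a diffeomorphism
to the sequence will in general make its law singular to the original one. However, each
element consults only one term of the sequence. We shall see that the joint law of the terms
consulted by finitely many elements hardly changes, however small their supports may be.

\medskip
Thurston's theorem says that a finitely generated group $N$ with $H^1(N;\R)=0$ can only act
trivially. When $N$ is normal in a larger group that acts, we can replace the vanishing of
$H^1(N;\R)$ by a condition on the monodromy.

\begin{thmA}\label{stability}
Let $N$ be a finitely generated normal subgroup of a countable group $\G$, and let $\rho$ be a
homomorphism from $\G$ to $\D$ or to $\Germ$ with $\rho(N)\ne\{1\}$. Then there are a
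subgroup $\G_0$ of finite index in $\G$ and a non-zero $\G_0$-invariant subspace
$W\subset H^1(N;\R)$ on which $\G_0$ acts by similarities of some inner product.
\end{thmA}

A linear action is {\em strongly irreducible} if no subgroup of finite index preserves a
proper non-zero subspace.

\begin{cor}\label{irreducible}
Let $N$ be a finitely generated normal subgroup of a countable group $\G$. If the action of
$\G$ on $H^1(N;\R)$ is strongly irreducible and has infinite image, then every homomorphism
from $\G$ to $\D$ or to $\Germ$ is trivial on $N$.
\end{cor}

The case $N=\Z^2$ recovers the non-embedding theorem of Navas quoted above. In general $N$
need not be abelian, and the extension need not split.

\medskip\noindent{\bf Example.}
Let $L$ be a leaf of a transversely oriented $C^1$ foliation of codimension one. Suppose that
$L$ is a bundle with fibre a closed orientable surface $\Sigma$ of genus $g\ge1$, whose
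homological monodromy has finite index in $\mathrm{Sp}_{2g}(\Z)$. Apply Corollary
\ref{irreducible} to the image of $\pi_1(\Sigma)$ in $\pi_1(L)$, and to the holonomy on either
side of $L$. It follows that every loop in a fibre has trivial holonomy, although
$H^1(\Sigma;\R)\ne0$.

\bigskip
Our last result concerns braid groups. For $n\ge5$ the commutator subgroup of $B_n$ is
finitely generated and perfect \cite{GL}, so Thurston's theorem rules out faithful $C^1$
actions on the interval. It does not do so for $B_4$, which is locally indicable. Baik, Kim
and Koberda \cite{BKK} exclude faithful actions of $B_4$ on compact one-manifolds when the
derivatives have bounded variation. For the interval we remove that hypothesis.

\begin{thmA}\label{braid}
Every homomorphism from $B_4$ to $\D$ or to $\Germ$ factors through the epimorphism
$B_4\to B_3$ that identifies the standard generators $\s_1$ and $\s_3$. In particular it is
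not injective.
\end{thmA}

\noindent{\bf Remarks.}
Theorem \ref{braid} does not pass to subgroups of finite index. The pure braid groups are
residually torsion-free nilpotent \cite{FR}, and hence act faithfully by $C^1$ diffeomorphisms
of the closed interval \cite{FF}.

In none of the theorems can $C^1$ be weakened to bi-Lipschitz, since every countable group of
homeomorphisms of the closed interval is conjugate to a bi-Lipschitz group \cite{DKN}.

Our proof uses the fact that a diffeomorphism carries each interval $(0,t)$ to another such
interval. We do not know whether Theorem \ref{main} holds for germs tangent to the identity
in higher dimensions.

\medskip
In \S\ref{background} we collect the facts about orders and measures that are needed later.
The estimate on which everything depends, Theorem \ref{estimate}, is proved in \S\ref{tech}.
Theorems \ref{main} and \ref{recurrent} are deduced from it in \S\ref{germs} for germs, and in
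\S\ref{interval} for diffeomorphisms. Theorem \ref{stability} and its corollary are proved in
\S\ref{normal}, and Theorem \ref{braid} in \S\ref{braids}.

\section{Some facts about orders and measures}\label{background}

A positive cone $P$ is {\em Conradian} if for all $f,g\in P$ there is an $n>0$ with
$g^{-1}fg^n\in P$. The following lemma is due to Witte Morris. We include the short proof.

\begin{lem}[\cite{Mo}]\label{poincare}
With respect to an invariant random left order on a countable group $G$, almost every cone is
recurrent. Every recurrent cone is Conradian.
\end{lem}

\begin{proof}
Given $h\in G$ and finite sets $E\subset F\subset G$, apply the Poincar\'e recurrence theorem
to the transformation $P\mapsto hPh^{-1}$ and the set $\{P:P\cap F=E\}$. There are only
countably many triples $(h,E,F)$, so the first assertion follows.

If $P$ is recurrent and $f,g\in P$, then $f\in g^nPg^{-n}$ for some $n>0$. Hence
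$g^{-1}fg^n=g^{n-1}(g^{-n}fg^n)\in P$.
\end{proof}

We shall also use two classical theorems.

\begin{thm}[Conrad \cite{Co}]\label{conrad}
If $P$ is a Conradian cone in a non-trivial finitely generated group $N$, then there is a
non-zero homomorphism $\tau:N\to\R$ that is non-negative on $P$.
\end{thm}

\begin{thm}[Furstenberg \cite{Fu}; see also {\cite[\S3.2]{Zi}}]\label{furstenberg}
Let $W$ be a non-zero finite-dimensional real vector space, and let $\nu$ be a Borel
probability measure on the projective space $\mathbb{P}(W)$ for which every proper projective
subspace is null. Then the stabiliser of $\nu$ in $\mathrm{PGL}(W)$ is compact.
\end{thm}

The next consequence of Theorem \ref{furstenberg} is standard.

\begin{cor}\label{similar}
Let $\G$ act linearly on a finite-dimensional real vector space $V$, preserving a Borel
probability measure $\nu$ on $\mathbb{P}(V)$. Then some subgroup of finite index preserves a
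non-zero subspace $W$ and acts on it by similarities of some inner product.
\end{cor}

\begin{proof}
Let $d$ be the least dimension of a subspace $W$ with $\nu(\mathbb{P}(W))>0$. Distinct
subspaces of dimension $d$ meet in a null set. Hence the largest measure of such a subspace is
attained, and by only finitely many of them. These are permuted by $\G$, so a subgroup $\G_0$
of finite index preserves one of them, say $W$.

Theorem \ref{furstenberg} applies to the normalised restriction of $\nu$ to $\mathbb{P}(W)$.
Thus the maps $|\det(\gamma|_W)|^{-1/d}\,\gamma|_W$, for $\gamma\in\G_0$, form a relatively
compact group. Such a group preserves an inner product.
\end{proof}

For probability measures $\mu,\nu$ on the same space we write
$$d(\mu,\nu):=\sup_E|\mu(E)-\nu(E)|.$$
This distance does not increase when both measures are pushed forward by a measurable map, or
by a Markov kernel. If $\mu$ and $\nu$ both dominate a measure of total mass $c$, then
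$d(\mu,\nu)\le1-c$.

Let $U_1,\dots,U_m$ be Borel subsets of $\R$, and let $x_1,x_2,\dots$ be a sequence of reals.
The {\em first visit} to $U_j$ is the term $y_j=x_i$ for which $i$ is least with $x_i\in U_j$.
If there is no such term we put $y_j=*$. When the $x_i$ are independent with law $\mu$, we
denote the law of $(y_1,\dots,y_m)$ by $\Lambda_\mu$. The point of the next lemma is that the
bound does not depend on the sets $U_j$.

\begin{lem}\label{visits}
Suppose that $e^{-\kappa}\mu\le\nu\le e^{\kappa}\mu$, where $\kappa\ge0$. Then
$\Lambda_\nu\ge e^{-2m\kappa}\Lambda_\mu$, and so $d(\Lambda_\mu,\Lambda_\nu)\le2m\kappa$.
\end{lem}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Put $U:=\bigcup_jU_j$. If $\mu(U)=0$
then $\nu(U)=0$, and under either law every $y_j$ is almost surely $*$. So assume that
$\mu(U)>0$.

For a sequence with law $\mu$, the first visit $z$ to $U$ exists almost surely and has the
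conditional law $\mu(\,\cdot\mid U)$. The terms after it are independent with law $\mu$, and
are independent of $z$. If $z\in U_j$ then $y_j=z$. The other $y_j$, of which there are at
most $m-1$, are the first visits of this later sequence. The same description holds for $\nu$.

Write $\Lambda^z_\mu$ and $\Lambda^z_\nu$ for the resulting laws of $(y_1,\dots,y_m)$ given
$z$. By induction $\Lambda^z_\nu\ge e^{-2(m-1)\kappa}\Lambda^z_\mu$ for each $z\in U$.
Moreover $\nu(\,\cdot\mid U)\ge e^{-2\kappa}\mu(\,\cdot\mid U)$. Integrating over $z$ gives the
required inequality.
\end{proof}

\section{The main estimate}\label{tech}

Let $x=(x_0,x_1,x_2,\dots)$ be a sequence in $(0,1)$ and let $f\in\D$. If $f$ fixes every
$x_i$, put $s_x(f):=0$. Otherwise let $i$ be least with $f(x_i)\ne x_i$, and let
$s_x(f)\in\{1,-1\}$ be the sign of $f(x_i)-x_i$. This is the classical way of ordering a group
of homeomorphisms of the line. For $h\in\D$ we write $hx$ for the sequence $(h(x_i))_{i\ge0}$.

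\begin{lem}\label{signs}
For all $f,g,h\in\D$:
\begin{enumerate}
\item $s_x(f^{-1})=-s_x(f)$;
\item if $s_x(f)=s_x(g)=1$ then $s_x(fg)=1$;
\item $s_x(h^{-1}fh)=s_{hx}(f)$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (3) hold because the maps are increasing. For (2), let $i$ be least such that
$f$ or $g$ moves $x_i$. Then $fg$ fixes the earlier terms, and
$fg(x_i)\ge f(x_i)\ge x_i$, where at least one of the two inequalities is strict.
\end{proof}

For $0<\e<1$ we define a random sequence $\xi=\xi^\e$ in two steps.
\begin{itemize}
\item Choose $\xi_0\in[\e^2,\e]$ so that $\log\xi_0$ is uniformly distributed.
\item Given $\xi_0$, choose $\xi_1,\xi_2,\dots$ independently and uniformly in $(0,\xi_0)$.
\end{itemize}

It matters that the right-hand end of the sampling interval is itself random. The support of
a diffeomorphism can thin out so quickly towards $0$ that almost all of its length in $(0,t)$
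lies very close to $t$. A small change in a fixed endpoint could then alter the signs completely.

\begin{thm}\label{estimate}
Let $h,f_1,\dots,f_m\in\D$. Let $\alpha_\e$ and $\beta_\e$ be the laws of the random vectors
$$\big(s_\xi(f_1),\dots,s_\xi(f_m)\big)\quad\text{and}\quad
\big(s_{h\xi}(f_1),\dots,s_{h\xi}(f_m)\big)$$
respectively, where $\xi=\xi^\e$. Then $d(\alpha_\e,\beta_\e)\to0$ as $\e\to0$.
\end{thm}

\begin{proof}
Put $\lambda:=h'(0)>0$, $\ell:=\log(1/\e)$ and
$$\eta:=\sup_{0\le t\le\e}\big|\log(h'(t)/\lambda)\big|.$$
Since $h'$ is continuous, $\eta\to0$ as $\e\to0$. For $t,u\in(0,\e]$, both $h'(u)$ and $h(t)/t$
lie between $\lambda e^{-\eta}$ and $\lambda e^{\eta}$. Hence
\begin{equation}\label{ratio}
e^{-2\eta}\le\frac{t\,h'(u)}{h(t)}\le e^{2\eta}.
\end{equation}

\medskip\noindent{\bf Step 1.} We compare the laws $p$ of $\xi_0$ and $q$ of $h(\xi_0)$.

The variable $\log\xi_0$ is uniform on the interval $J:=[2\log\e,\log\e]$, of length $\ell$.
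We have $\log h(\xi_0)=H(\log\xi_0)$, where $H(v):=\log h(e^v)$. By (\ref{ratio}) with $u=t$,
the derivative of $H$ on $J$ is at most $e^{2\eta}$. So $\log h(\xi_0)$ has density at least
$e^{-2\eta}/\ell$ on $H(J)$.

Also $|H(v)-v|\le|\log\lambda|+\eta$ on $J$. Therefore $J\cap H(J)$ has length at least
$\ell-2(|\log\lambda|+\eta)$. On this intersection both densities are at least
$e^{-2\eta}/\ell$, and it follows that
\begin{equation}\label{first}
d(p,q)\le2\eta+\frac{2(|\log\lambda|+\eta)}{\ell}.
\end{equation}

\medskip\noindent{\bf Step 2.} We compare the remaining terms, given the first.

For $y\in(0,1)$ let $\mu_y$ be the uniform measure on $(0,y)$. Let $K_y$ be the law of
$(s_x(f_j))_{j}$ when $x_0=y$ and $x_1,x_2,\dots$ are independent with law $\mu_y$. By definition
$$\alpha_\e=\int K_y\,dp(y).$$

Now condition on $h(\xi_0)=y$, and put $t:=h^{-1}(y)\le\e$. The points $h(\xi_i)$, $i\ge1$, are
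then independent with law $\nu_y:=h_*\mu_t$. Let $K'_y$ be the corresponding law of the vector
of signs, so that
$$\beta_\e=\int K'_y\,dq(y).$$

The measure $\nu_y$ lives on exactly the same interval $(0,y)$ as $\mu_y$. Its density with
respect to $\mu_y$, at the point $h(u)$, is $h(t)/(t\,h'(u))$. By (\ref{ratio}),
$$e^{-2\eta}\mu_y\le\nu_y\le e^{2\eta}\mu_y.$$

Put $U_j:=\{u\in(0,y):f_j(u)\ne u\}$. If $f_j$ moves $y$, then $s_x(f_j)$ is determined by $y$.
If it does not, then $s_x(f_j)$ is determined by the first visit of $x_1,x_2,\dots$ to $U_j$.
Thus $K_y$ and $K'_y$ are the images of $\Lambda_{\mu_y}$ and $\Lambda_{\nu_y}$ under one and
the same map. Lemma \ref{visits}, with $\kappa=2\eta$, gives $d(K_y,K'_y)\le4m\eta$.

\medskip
Comparing each of $\alpha_\e$ and $\beta_\e$ with $\int K_y\,dq(y)$, and using (\ref{first}), we
obtain
$$d(\alpha_\e,\beta_\e)\le(4m+2)\eta+\frac{2(|\log\lambda|+\eta)}{\ell}.$$
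The right-hand side tends to $0$ with $\e$.
\end{proof}

\section{The case of germs}\label{germs}

In this section we prove the half of Theorem \ref{main} that concerns $\Germ$.

\begin{thm}\label{germcase}
Every countable subgroup $G$ of $\Germ$ has an invariant random left order.
\end{thm}

\begin{proof}
Choose a representative $\wt g\in\D$ of each $g\in G$, with $\wt 1$ the identity. Let $M_\e$ be
the law of the random subset
$$P_\xi:=\{g\in G:s_\xi(\wt g)=1\},\qquad\xi=\xi^\e.$$
This is a probability measure on the compact metrisable space $\{0,1\}^G$. So there is a
sequence $\e_k\to0$ along which $M_{\e_k}$ converges weakly to a probability measure $M$. Any
condition involving only finitely many elements of $G$ defines a set that is both open and
closed, and its probability therefore passes to the limit.

All terms of $\xi$ lie in $(0,\e]$. Hence, once $\e$ is small enough, two given
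diffeomorphisms with the same germ have the same sign $s_\xi$. We use this repeatedly.

\medskip
We first check that $M$ is carried by $\LO(G)$. Clearly $1\notin P_\xi$. Fix $f,g\in G$. The
maps $\wt f\,\wt g$ and $\wt{fg}$ have the same germ. So for small $\e$, Lemma \ref{signs}(2)
shows that $fg\in P_\xi$ whenever $f,g\in P_\xi$.

Next fix $g\ne1$. Since its germ is non-trivial, $\wt g$ moves every point of some non-empty
open subset of $(0,\xi_0)$, whatever the value of $\xi_0$. Almost surely some $\xi_i$ lies in
this subset, so $s_\xi(\wt g)\ne0$. For small $\e$, Lemma \ref{signs}(1) now shows that almost
surely exactly one of $g,g^{-1}$ lies in $P_\xi$.

Each of these conditions therefore holds $M$-almost surely. There are countably many of them,
and together they define $\LO(G)$.

\medskip
To check invariance, fix $h,g_1,\dots,g_m\in G$. The diffeomorphism
$\wt h^{-1}\wt g_j\wt h$ represents $h^{-1}g_jh$. So for small $\e$, Lemma \ref{signs}(3) gives
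$$g_j\in hP_\xi h^{-1}\iff s_{\wt h\xi}(\wt g_j)=1\qquad(1\le j\le m).$$
By Theorem \ref{estimate}, the distance between the laws of $P_\xi\cap\{g_1,\dots,g_m\}$ and of
$hP_\xi h^{-1}\cap\{g_1,\dots,g_m\}$ tends to $0$. Thus $M$ and its image under conjugation by
$h$ have the same finite-dimensional marginals, and so they are equal.
\end{proof}

\section{The case of diffeomorphisms}\label{interval}

To pass from germs to diffeomorphisms we look at the leftmost point of the support, as in the
usual ordering of groups of piecewise linear maps \cite{Ch}. The germs at that point are
ordered at random, independently for different points.

\begin{pfof}{Theorem \ref{main}}
By Theorem \ref{germcase} we may assume that $G$ is a countable subgroup of $\D$. For $g\ne1$ put
$$a(g):=\inf\{t:g(t)\ne t\}\in[0,1).$$
Then $g$ fixes $[0,a(g)]$ pointwise, and its right-hand germ at $a(g)$ is non-trivial. We have
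$a(g^{-1})=a(g)$ and $a(hgh^{-1})=h(a(g))$. In particular $A:=\{a(g):g\ne1\}$ is a countable
$G$-invariant set.

For $a\in A$, let $G_a$ be the group of right-hand germs at $a$ of the elements of $G$ that
fix $a$. Identifying $[a,1)$ affinely with $[0,1)$ makes $G_a$ a countable subgroup of $\Germ$.
Conjugation by $h\in G$ induces an isomorphism $G_a\to G_{h(a)}$, and hence a homeomorphism
$h_*:\LO(G_a)\to\LO(G_{h(a)})$.

Choose one point $a$ in each $G$-orbit in $A$, and use Theorem \ref{germcase} to choose an
invariant random left order $M_a$ on $G_a$. Define $M_{h(a)}$ to be the image of $M_a$ under
$h_*$. This does not depend on the choice of $h$, because an element that fixes $a$ acts on
$G_a$ by an inner automorphism, and so preserves $M_a$. It follows that the product measure
$\prod_{a\in A}M_a$ is invariant under the natural action of $G$ on $\prod_{a\in A}\LO(G_a)$.

Given a family $(P_a)_{a\in A}$ in this product, put
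$$P:=\{g\ne1:\text{the right-hand germ of $g$ at $a(g)$ lies in $P_{a(g)}$}\}.$$
For $g\ne1$, exactly one of $g,g^{-1}$ lies in $P$. Suppose that $f,g\in P$, and let $a$ be the
smaller of $a(f)$ and $a(g)$. Both $f$ and $g$ fix $[0,a]$ pointwise. Their germs at $a$ lie in
$P_a\cup\{1\}$, and at least one lies in $P_a$. So the germ of $fg$ at $a$ lies in $P_a$. Hence
$a(fg)=a$ and $fg\in P$.

Thus $(P_a)\mapsto P$ is a map to $\LO(G)$. It is continuous and $G$-equivariant, so it sends
the product measure to an invariant random left order on $G$.
\end{pfof}

\begin{pfof}{Theorem \ref{recurrent}}
Combine Theorem \ref{main} with Lemma \ref{poincare}.
\end{pfof}

\section{Normal subgroups and stability}\label{normal}

If $N$ is normal in $G$, then $G$ acts on $H^1(N;\R)=\mathrm{Hom}(N,\R)$ by
$(g\cdot\tau)(n)=\tau(g^{-1}ng)$.

\begin{lem}\label{characters}
Let $G$ be a countable group with an invariant random left order, and let $N$ be a non-trivial
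finitely generated normal subgroup. Then $H^1(N;\R)\ne0$, and $G$ preserves a Borel
probability measure on $\mathbb{P}(H^1(N;\R))$.
\end{lem}

\begin{proof}
Restricting orders to $N$ gives a probability measure $M$ on $\LO(N)$ that is invariant under
conjugation by $G$, and in particular by $N$. By Lemma \ref{poincare} and Theorem
\ref{conrad}, for $M$-almost every $P$ there is a non-zero $\tau\in H^1(N;\R)$ that is
non-negative on $P$.

Such a $\tau$ is unique up to a positive factor. Indeed, let $\tau'$ be another, and regard both
as linear functionals on $H_1(N;\R)$. If they are not positive multiples of each other, then the
open cone $\{\tau>0>\tau'\}$ is non-empty, and so contains the class of some $n\in N$. But then
neither $n$ nor $n^{-1}$ lies in $P$, although $n\ne1$.

Let $S$ be the sphere of rays in $H^1(N;\R)$. The set
$$X:=\{(P,[\tau])\in\LO(N)\times S:\tau\ge0\text{ on }P\}$$
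is closed and $G$-invariant. We have shown that its projection to $\LO(N)$ is injective, and
that the image $Y$ has full measure. By compactness $X$ is the graph of a continuous
equivariant map $Y\to S$. Push $M$ forward by this map, and then to projective space.
\end{proof}

\begin{pfof}{Theorem \ref{stability}}
The group $\rho(\G)$ has an invariant random left order by Theorem \ref{main}, and $\rho(N)$ is
a non-trivial finitely generated normal subgroup of it. By Lemma \ref{characters}, $\G$
preserves a probability measure on $\mathbb{P}(H^1(\rho(N);\R))$. Composition with $\rho$
embeds $H^1(\rho(N);\R)$ equivariantly in $H^1(N;\R)$. Now apply Corollary \ref{similar}.
\end{pfof}

\begin{pfof}{Corollary \ref{irreducible}}
Suppose that some homomorphism is non-trivial on $N$, and take $\G_0$ and $W$ as in Theorem
\ref{stability}. Strong irreducibility forces $W=H^1(N;\R)$. Since $\G_0$ preserves the lattice
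$H^1(N;\Z)$, its elements have determinant $\pm1$, and so act by isometries. A group of
isometries that preserves a lattice is finite. Hence the image of $\G$ is finite, contrary to
hypothesis.
\end{pfof}

\noindent{\bf Remark.}
One cannot replace similarities by isometries in Theorem \ref{stability}. Let
$T\in\mathrm{SL}_2(\Z)$ have trace greater than $2$. Then $\Z^2\rtimes_T\Z$ acts faithfully on
$\R$ by increasing affine maps. Cutting the projective line open at infinity gives a faithful
smooth action on a closed interval. Here $W$ has to be an eigenline, and the eigenvalues are
not $\pm1$.

\section{The braid group on four strands}\label{braids}

\begin{pfof}{Theorem \ref{braid}}
Put $a:=\s_3\s_1^{-1}$, $b:=\s_2a\s_2^{-1}$ and $N:=\langle a,b\rangle$. The following
relations in $B_4$ are classical (see \cite{GL}):
\begin{equation}\label{conj}
\s_1a\s_1^{-1}=a,\qquad\s_1b\s_1^{-1}=a^{-1}b,\qquad
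\s_2a\s_2^{-1}=b,\qquad\s_2b\s_2^{-1}=ba^{-1}b.
\end{equation}
The first and third are immediate. For the second, the braid relations give
\begin{align*}
\s_1b\s_1^{-1}
&=(\s_1\s_2\s_3\s_2^{-1}\s_1^{-1})(\s_1\s_2\s_1^{-1}\s_2^{-1}\s_1^{-1})\\
&=(\s_1\s_3^{-1}\s_2\s_3\s_1^{-1})\,\s_2^{-1}=a^{-1}b.
\end{align*}
The fourth follows on conjugating $a$ by each side of $\s_1\s_2\s_1=\s_2\s_1\s_2$.

By (\ref{conj}), conjugation by $\s_1$ or $\s_2$ maps $N$ onto itself. Since $\s_3=a\s_1$, the
subgroup $N$ is normal. It is therefore the normal closure of $a$, which is the kernel of the
given epimorphism $B_4\to B_3$. This kernel is non-trivial, because $a$ permutes the strands
non-trivially.

Embed $H^1(N;\R)$ in $\R^2$ by $\tau\mapsto(\tau(a),\tau(b))$. By (\ref{conj}), the elements
$\s_1^{-1}$ and $\s_2^{-1}$ act as the restrictions of the linear maps
$$u_1(x,y)=(x,\,y-x),\qquad u_2(x,y)=(y,\,2y-x).$$
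Both are non-trivial and unipotent. For $k\ge1$ the only invariant line of $u_1^k$ is
$\{x=0\}$, and the only invariant line of $u_2^k$ is $\{x=y\}$.

Suppose that a homomorphism from $B_4$ to $\D$ or to $\Germ$ is non-trivial on $N$, and take
$\G_0$ and $W$ as in Theorem \ref{stability}. For some $k\ge1$ both $\s_1^k$ and $\s_2^k$ lie in
$\G_0$. Then $W$ is invariant under $u_1^k$ and $u_2^k$, so $W=\R^2$. But a non-trivial unipotent
map is not a similarity of any inner product. This contradiction completes the proof.
\end{pfof}

\end{document}
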